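\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathbb C}
\def\Cnn{\C^{n\times n}}
\def\E{\mathbb E}
\def\Prob{\mathsf{Prob}}
\def\Oh{\mathcal O}
\def\Id{\mathsf{Id}}
\def\mcN{\mathcal N}
\def\tr{\operatorname{tr}}
\def\e{\varepsilon}
\def\s{\sigma}
\def\la{\lambda}
\def\oA{\overline A}
\def\hA{\widehat A}
\def\dpr{d_{\mathbb P}}
\def\Mod{\mathsf{Mod}}
\def\ro{\mathsf u}

\title{\bf An eigenpair for less than the price of a matrix product}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
{\small {\bf Abstract.}
We give a numerically stable algorithm that computes an approximate
eigenpair, in Smale's sense, of a complex Gaussian $n\times n$ matrix with
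$\Oh(n^{2.208})$ bit operations. The exponent is below the $9/4$ of the fastest
matrix multiplication. For a Gaussian perturbation of size $\s$ of any matrix
of Frobenius norm one, the cost is $\Oh(n^{2.208}+n^{1.354}/\s)$ up to
logarithmic factors. The algorithm may fail, with a probability chosen by the
user. We also show that its exponent is optimal among methods that see the
matrix only through products with blocks of vectors.}
\end{quote}
\medskip

\hfill\begin{minipage}{8cm}
{\small{\em It is the first algorithm to achieve nearly matrix multiplication
time for diagonalization in any model of computation [\dots], thereby matching
the complexity of other dense linear algebra operations [\dots]}

\hfill Banks, Garza-Vargas, Kulkarni, and Srivastava~\cite{BGKS}}
\end{minipage}
\bigskip

\section{Introduction}

\subsection{The problem}

B\"urgisser and Cucker~\cite[Theorem~2.22]{BC} showed that one eigenpair of a
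complex $n\times n$ matrix can be computed, stably and with strong accuracy,
at average cost $\Oh(n^8)$ and smoothed cost $\Oh(n^8/\s^2)$. The work quoted
above brought such bounds down to $n^{\omega+o(1)}$, where $\omega$ is the
exponent of matrix multiplication. We now know that $\omega\le9/4$~\cite{OAI1},
and equality has been announced~\cite{OAI3}.

Matrix multiplication time is a natural target when all eigenpairs are wanted.
We ask whether it is also the price of a single one, for a dense matrix with
no structure and no spectral gap to speak of. We find the smaller exponent
\[
  \frac32+\frac1{\sqrt2}=2.2071\ldots
\]
both on the average and in a smoothed analysis with $\s\ge n^{-0.85}$.

\subsection{A few words on approximations}

We keep the requirement of~\cite{BC}: Newton's method, started at the output,
must converge at once and quadratically to a true eigenpair.

One guarantee is weaker than in~\cite{BC}. Our algorithm is correct with
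probability $1-\delta$, at a price polylogarithmic in $1/\delta$, instead of
almost surely. In the model of computation of~\cite{BC} the almost sure
guarantee can be restored without changing the bounds
(Proposition~\ref{prop:errorless}). We do not know how to restore it when
bit operations are counted.

\subsection{A few words on complexity}

The algorithm multiplies the input repeatedly by blocks of $k$ vectors. The
main point is that about $\sqrt{n/k}$ such products suffice. With schoolbook
arithmetic wide blocks are wasteful. With fast rectangular multiplication a
block of width $n^{1/\sqrt2}$ costs only $n^{2.061}$, and about $n^{0.147}$ of
them are needed.

One would like a cost of $n^{2+o(1)}$, the size of the input. We prove that
block products cannot improve on our exponent. If products of widths
$k_1,k_2,\ldots$ with a Gaussian matrix or its adjoint locate any one of its
eigenvectors, even roughly, then $\sum_j\sqrt{k_j}$ is at least of order
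$\sqrt n/\log^3n$. This says nothing about algorithms that use the entries of
the matrix in other ways. Nor do we claim that our dependence on $\s$ is
optimal, or improve the cost of computing all $n$ eigenpairs.

\subsection{A few words on numerical stability}

As in~\cite{BGKS}, we call an algorithm stable when it works with numbers of
polylogarithmic length. Rounding errors are part of our analysis, and costs are
counted in bit operations. This matters: if operations on long numbers have
unit cost, a whole matrix product can be hidden in two matrix--vector products
(see \S\ref{sec:errorless}).

\subsection{Previous and related work}

The homotopy method of~\cite{BC} was refined in~\cite{ABBCS}, where one
eigenpair has average cost $\Oh(n^7)$. The spectral bisection algorithm
of~\cite{BGKS} diagonalizes any matrix in nearly matrix multiplication time.
Together with the condition estimates of~\cite{BC} it yields approximate
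eigenpairs with exponent $\omega$, the best bound we know of in the
literature. We use it as a subroutine on a smaller matrix.
Colbrook~\cite{Col1,Col2} has obtained a deterministic algorithm, and one with
logarithmic precision, both at nearly cubic cost.

Trading the depth of a block Krylov space against its width, so as to profit
from fast multiplication, is an idea we take from work on sparse linear
systems~\cite{PV} and low-rank approximation~\cite{KW}. Convergence of the
Arnoldi method under a gap assumption is studied in~\cite{CEMMU}. Our
convergence bound uses Potapov's matrix Blaschke products~\cite{Pot}. It also
needs a bound on the local number of eigenvalues, of the kind known as a Wegner
estimate (see~\cite{EJ}); we prove the version we use. To extract eigenpairs
from a subspace we use Shao's randomized Rayleigh--Ritz procedure~\cite{Shao}.

Lower bounds on matrix--vector products obtained by planting an eigenvector go
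back to Simchowitz, El Alaoui, and Recht~\cite{SER}. Chen and Zhang~\cite{CZ}
treat nonsymmetric matrices with an outlying eigenvalue. In our setting there is
no outlier, any eigenvector is an acceptable answer, and the widths vary.

\subsection{Structure of the exposition}

Section~\ref{sec:main} fixes notation, describes the algorithm, and states the
results (Theorems~\ref{thm:block}, \ref{thm:main}, and~\ref{thm:lower}).
Sections~\ref{sec:det} to~\ref{sec:upper} prove the upper bounds, and
Section~\ref{sec:lower} proves the lower bound.

\section{Preliminaries, Basic Ideas, and Main Results}\label{sec:main}

\subsection{Condition and approximate eigenpairs}

We write $\|\ \|$ for the operator norm, $\|\ \|_F$ for the Frobenius norm,
$\dpr$ for the angle between two complex lines, and $P_X$ for the orthogonal
projection onto a subspace $X$. The spectral radius of $A$ is $\varrho$.
Eigenvectors have norm one. For $A\in\Cnn$, $\zeta\in\C$, and a unit vector
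$x$, put
\[
  A_{\zeta,x}:=P_{x^\perp}(A-\zeta\Id)|_{x^\perp},\qquad
  J(A,\zeta,x):=xx^*+(A-\zeta\Id)(\Id-xx^*).
\]
The matrix $J$ is block upper triangular with diagonal blocks $1$ and
$A_{\zeta,x}$. Hence
\begin{equation}\label{eq:J}
  \|A_{\zeta,x}^{-1}\|\le\|J(A,\zeta,x)^{-1}\|\le1+(1+\|A\|)\|A_{\zeta,x}^{-1}\|.
\end{equation}

A pair $(\zeta,x)$ is an \emph{approximate eigenpair} of $A$, associated with
the eigenpair $(\la,v)$, if for every $j$ its $j$th Newton iterate is at most
$2^{1-2^j}$ times as far from $(\la,v)$ as $(\zeta,x)$
is~\cite[Definition~2.11]{BC}. We need only Armentano's sufficient condition
(\cite[Theorem~5]{Arm}, see also~\cite{ABBCS}), which holds whenever
\begin{equation}\label{eq:criterion}
  \|A_{\la,v}^{-1}\|\,\big(|\zeta-\la|+\|A\|_F\,\dpr(x,v)\big)\le\tfrac15 .
\end{equation}
We also use the following case of~\cite[Theorem~V.2.7]{SS}.

\begin{lemma}\label{lem:stewart}
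Let $(\la,v)$ be an eigenpair of a square matrix $H$, and let $T\ge1$ bound
$\|H\|$ and $\|H_{\la,v}^{-1}\|$. If $\|E\|\le1/(40T^3)$, then $H+E$ has an
eigenpair $(\la',v')$ with $\la'$ simple, $|\la'-\la|\le9T^2\|E\|$, and
$\dpr(v,v')\le4T\|E\|$. \qed
\end{lemma}

\subsection{Gaussian measures}

A \emph{standard Gaussian} vector or matrix has independent entries with
density $\pi^{-1}e^{-|z|^2}$. We write $A\sim\mcN(\oA,\s^2\Id)$ if $A=\oA+\s G$
with $G$ standard Gaussian. By~\cite[Theorem~2.16]{BC}, the eigenpairs
$(\la_i,v_i)$ of such a matrix satisfy
\begin{equation}\label{eq:cond}
  \E\sum_i\|A_{\la_i,v_i}^{-1}\|^2\le\frac{en^2}{2\s^2}.
\end{equation}
If $X$ is a fixed $m\times m$ matrix, then
\begin{equation}\label{eq:inv}
  \Prob\{\|(X+G)^{-1}\|_F^2>t\}\le m^2/t .
\end{equation}
Indeed, a row of the inverse has norm $1/s$, where $s$ is the distance from a
column to the span of the others, and $\Prob\{s^2<y\}\le y$. We also recall that
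$\|G\|\le4\sqrt n$ except with probability $e^{-n}$. Finally, by Kostlan's
theorem~\cite{Kos}, the squared moduli of the eigenvalues of $G$ are distributed
as independent Gamma variables with parameters $1,\ldots,n$.

The average analysis is the case $\oA=0$, $\s=1$. The smoothed analysis
of~\cite{BC} takes $\|\oA\|_F=1$ and $0<\s\le1$, and truncates the Gaussian. The
truncation at most doubles the density~\cite[Lemma~2.18]{BC}, and so at most
doubles our failure probabilities. We therefore omit it.

\subsection{Fast linear algebra}\label{sec:fast}

For $\kappa\in[0,1]$ let $\omega(\kappa)$ be the exponent of multiplying an
$n\times n$ matrix by an $n\times\lceil n^\kappa\rceil$ matrix, so that
$\omega=\omega(1)$. These exponents are the same over $\mathbb Q$ and $\C$. By
rounding to integers and multiplying exactly, such a product can be computed to
$\ell$ binary digits, normwise, in $\Oh(n^b(\ell+\log n)^{\Oh(1)})$ bit
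operations for any fixed $b>\omega(\kappa)$. Define
\[
  \beta:=\min_{0\le\kappa\le1}\Big(\omega(\kappa)+\frac{1-\kappa}2\Big).
\]
Uzna\'nski~\cite[Corollary~1.2]{Uzn} proved that
\begin{equation}\label{eq:uzn}
  \omega(\kappa)\le1+\kappa+\frac1{4\kappa}\qquad(\kappa\ge\tfrac12);
\end{equation}
see also~\cite{ABZ}. Taking $\kappa=1/\sqrt2$ gives
$\beta\le\frac32+\frac1{\sqrt2}$. The earlier bound
$\omega(0.709)<2.092$ of~\cite{OAI2} already gives $\beta<2.2375<9/4$.

We invert matrices by the iteration $X\mapsto2X-XMX$, started at
$M^*/\|M\|_F^2$. A step with rounding error $E$ replaces $\Id-XM$ by
$(\Id-XM)^2-EM$. Thus, if $\|M\|_F$ and $\|M^{-1}\|$ are at most $2^\ell$, then
$\Oh(\ell)$ products with $\Oh(\ell)$ digits give $\ell$ digits of $M^{-1}$.

\begin{theorem}[\cite{BGKS}]\label{thm:eig}
There is a randomized algorithm {\sf EIG} which, given $H\in\C^{m\times m}$ with
$\|H\|\le1$ and $\ro>0$, returns with probability at least $1-14/m$ an
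invertible $V$ and a diagonal $D$ with $\|H-VDV^{-1}\|\le\ro$. For any fixed
$b>\omega$ it uses $\Oh(m^b\log^2(m/\ro))$ operations on numbers with
$\Oh(\log^4(m/\ro)\log m)$ bits. \qed
\end{theorem}

\subsection{The block algorithm}

To isolate an outermost eigenvalue we apply a polynomial filter to the starting
block. A power of degree about $1/\eta$ damps the eigenvalues of modulus below
$(1-\eta)\varrho$, and the remaining ones have to be annihilated. A scalar filter
that does so loses a factor of about $\exp(-(\eta\varrho/\s)^2)$ at the target.
With $k$ starting vectors the filter is a $k\times k$ matrix, and only its
\emph{determinant} has to vanish at the unwanted eigenvalues. The loss is then
the $k$th root of the scalar one. This allows $\eta\approx\s\sqrt k/\varrho$,
which is $\sqrt{k/n}$ for a Gaussian matrix.

We assume $n\ge28$. Besides $A$, the algorithm is given $0<\s\le1$,
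$0<\delta\le\frac12$, a width $1\le k\le n$, and a number $R\ge\sqrt n$. Put
\[
  \Lambda:=\frac n{\s\delta},\qquad L:=\log\Lambda,\qquad
  \eta:=\min\Big\{\frac12,\frac{\sqrt{kL}}R\Big\},
\]
\[
  \e:=\Lambda^{-c_1},\qquad d:=\lceil c_2L/\eta\rceil,\qquad
  \tau:=\Lambda^{-c_3},\qquad\ro:=\Lambda^{-c_4},\qquad m:=k(d+1).
\]
Here $c_1,c_2,c_3,c_4$ are absolute constants, each large in terms of the
previous ones.

\medskip
\noindent\begin{minipage}{\textwidth}
\hrule\smallskip
\noindent{\bf Algorithm} {\sf Outer\_Eigenpairs}
\smallskip\hrule
\begin{enumerate}
\item If $m\ge n$, set $m:=n$ and $K:=\Omega:=\Id$, and go to step 4.
\item Draw independent standard Gaussian $B\in\C^{n\times k}$,
$Z\in\C^{n\times m}$, and $\Omega\in\C^{m\times n}$.
\item Compute $B_0:=B$ and $B_{j+1}:=AB_j$ for $j<d$, scaling each block by a
power of two to a Frobenius norm in $[\frac14,1]$. Set
$K:=[B_0,\ldots,B_d]+\tau Z$.
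\item Compute $AK$ and $H:=(\Omega K)^{-1}\Omega AK$.
\item Run {\sf EIG} on $H$, scaled to norm at most one, with accuracy $\ro$,
independently $\lceil\log_2(20/\delta)\rceil$ times.
\item For each pair $(\zeta,y)$ so obtained put $x:=Ky/\|Ky\|$. Return those
$(\zeta,x)$ for which $\|Ax-\zeta x\|\le\sqrt\e$.
\end{enumerate}
\hrule
\end{minipage}
\medskip

The input and the Gaussian variables are rounded to accuracy $\ro$, and all steps
other than {\sf EIG} are carried out with $\Oh(L)$ digits and normwise accuracy
$\ro$. A run that exceeds the time or the range of numbers allowed by the
analysis below is stopped.

\subsection{The main results}

\begin{theorem}\label{thm:block}
Let $A\sim\mcN(\oA,\s^2\Id)$ with $\|\oA\|\le1$, and suppose that
\[
  R\ge\sqrt n+\frac\nu\s,\qquad\text{where}\quad
  \nu:=\min\Big\{\|\oA\|,\frac{\|\oA\|_F}{\sqrt k}\Big\}.
\]
Algorithm {\sf Outer\_Eigenpairs} uses $A$ only in
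$\Oh(d)=\Oh(L+R\sqrt{L/k})$ products with $n\times k$ matrices, and its numbers
have $L^{\Oh(1)}$ bits. With probability at least $1-\delta$, over $A$ and the
choices of the algorithm, the following hold.
\begin{enumerate}
\item[(a)] Every returned pair satisfies~\eqref{eq:criterion} for some eigenpair
of $A$, and is therefore an approximate eigenpair.
\item[(b)] Every eigenpair $(\la,v)$ with $|\la|\ge(1-\eta/2)\varrho$ is
associated with a returned pair.
\end{enumerate}
If $k=\lceil n^\kappa\rceil$, with $\kappa$ and $b>\omega(\kappa)$ fixed, every
run takes $\Oh(d\,n^bL^{\Oh(1)})$ bit operations.
\end{theorem}

Choosing the width gives our improvement of the theorem of B\"urgisser and
Cucker.

\begin{theorem}\label{thm:main}
An approximate eigenpair of $A$, associated with an eigenvalue of largest
modulus, can be computed stably and with probability at least $1-\delta$ at the
following bit costs.
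\begin{enumerate}
\item[(a)] For $A\sim\mcN(0,\Id)$ and any fixed $b>\beta$, the cost is
$\Oh(n^b\log^{\Oh(1)}(2/\delta))$. In particular one can take $b=2.208$.
\item[(b)] For $A\sim\mcN(\oA,\s^2\Id)$ with $\|\oA\|_F\le1$ and $0<\s\le1$, the
cost is
\[
  \Oh\Big(\Big(n^{2.208}+\frac{n^{1.354}}\s\Big)\log^{\Oh(1)}\frac2{\s\delta}\Big).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
(i) Wider blocks serve for smaller $\s$. If $\s=n^{-s}$ with $\frac34<s<1$, the
choice $\kappa=2s-1$ gives the exponent
$\frac32+\frac\kappa2+\frac1{4\kappa}$, which is below $\frac94$. So the bound
beats $9/4$ for every fixed $s<1$. At $s=1$ the perturbation has about the same
Frobenius norm as $\oA$.

(ii) For $A\sim\mcN(0,\Id)$ and $k=\lceil n^{1/\sqrt2}\rceil$, Kostlan's theorem
shows that the annulus in Theorem~\ref{thm:block}(b) contains at least of the
order of $n\eta\ge n^{0.85}$ eigenvalues, with probability tending to one. All
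their eigenpairs are obtained in the same run.
\end{remark}

For a literal comparison with~\cite{BC} we record the following variant.

\begin{proposition}\label{prop:errorless}
Suppose that arithmetic operations and comparisons on real numbers are exact and
have unit cost. Then there is a randomized algorithm which halts almost surely
and whose output is always an approximate eigenpair. Its average cost is
$\Oh(n^{2.208})$, and its smoothed cost, given $\s$, is
$\Oh((n^{2.208}+n^{1.354}/\s)\log^{\Oh(1)}(2/\s))$.
\end{proposition}

We turn to optimality. A \emph{block product algorithm} learns about $A$ only by
asking for products $AB$ or $A^*B$. In round $j$ it chooses the side, the width
$k_j\le n$, and the matrix $B\in\C^{n\times k_j}$ in the light of all previous
answers. It may use randomness and unlimited exact computation.

\begin{theorem}\label{thm:lower}
There is $c>0$ such that the following holds for all large $n$. Let
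$A\sim\mcN(0,\Id)$. If a block product algorithm satisfies
\[
  \sum_j\sqrt{k_j}\le\frac{c\sqrt n}{\log^3n}
\]
on every run, then the probability that its output is within angle $\pi/4$ of
some eigenvector of $A$ is at most $1/n$. The same is true if a product of width
$n^\kappa$ is charged $n^{\omega(\kappa)}$ and the total charge never exceeds
$c\,n^\beta/\log^3n$.
\end{theorem}

Condition~\eqref{eq:criterion} forces an angle below $\pi/4$, because
$\|A\|_F\|A_{\la,v}^{-1}\|\ge1/\sqrt2$~\cite[Lemma~2.6]{BC}. So $\beta$ is the
exact exponent for this class of algorithms, whatever the true values of
$\omega(\kappa)$ are. Moreover, the number of products in
Theorem~\ref{thm:block} is optimal for every $k$ in the average case, up to
logarithmic factors.

\section{Some properties of Gaussian determinants}\label{sec:det}

In this section $n\ge2$, and $C$ denotes absolute constants. For $X\in\Cnn$ and
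$s>0$ let $\Phi_s(X):=\E|\det(X+\sqrt s\,G)|^2$. Expand the determinant in the
minors of $G$. Distinct minors are orthogonal, and one of order $j$ has second
moment $j!$. If $a_1,\ldots,a_n$ are the eigenvalues of $X^*X$ and $e_j$ is the
$j$th elementary symmetric polynomial, we obtain
\begin{equation}\label{eq:Phi}
  \Phi_s(X)=\sum_{j=0}^nj!\,s^je_{n-j}(a)
  =\int_0^\infty e^{-t}\det(st\,\Id+X^*X)\,dt .
\end{equation}

\begin{lemma}\label{lem:lip}
The function $\log\Phi_s$ is $2/\sqrt s$-Lipschitz for the Frobenius norm.
\end{lemma}

\begin{proof}
Write $\partial_i=\partial/\partial a_i$. The polynomial~\eqref{eq:Phi} is affine
in each $a_i$ and has nonnegative coefficients, so
$0\le a_i\partial_i\Phi_s\le\Phi_s$. Also
$\sum_i\partial_i\Phi_s=\sum_{j<n}(j+1)!\,s^je_{n-j-1}\le\Phi_s/s$. The gradient
of $\log\Phi_s$ with respect to the singular values $\sqrt{a_i}$ therefore has
squared norm $4\sum_ia_i(\partial_i\Phi_s/\Phi_s)^2\le4/s$. The vector of
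singular values is a $1$-Lipschitz function of $X$.
\end{proof}

\begin{lemma}\label{lem:det}
For all $X\in\Cnn$ and $0<\gamma\le\frac12$:
\begin{enumerate}
\item[(a)] $\E|\det(X+G)|^4\le n^C\,\Phi_1(X)^2$;
\item[(b)] $\Prob\{|\det(X+G)|^2\le(\gamma/n)^C\,\Phi_1(X)\}\le\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that, for $0<\vartheta\le\frac12$ and $p\in\{2,-1\}$,
\begin{equation}\label{eq:moment}
  \E\,\Phi_\vartheta(X+G)^p\le\vartheta^{-C}\,\Phi_{1+\vartheta}(X)^p .
\end{equation}
Put $s_0=1+\vartheta$ and $s_{j+1}=\max\{s_j/2,\vartheta\}$. This sequence
reaches $\vartheta$ in $\Oh(\log(1/\vartheta))$ steps. Let $X_0=X$ and
$X_{j+1}=X_j+\sqrt{s_j-s_{j+1}}\,G_j$ with independent standard Gaussian $G_j$.
The last $X_j$ is distributed as $X+G$.

Given $X_j$, the function $f=\log\Phi_{s_{j+1}}(X_{j+1})$ is $2$-Lipschitz in
$G_j$, by Lemma~\ref{lem:lip}. Gaussian concentration gives
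$\E e^{t(f-\E f)}\le e^{t^2}$ for real $t$. Since $\E e^f=\Phi_{s_j}(X_j)$, it
follows that $\log\Phi_{s_j}(X_j)-1\le\E f\le\log\Phi_{s_j}(X_j)$. Hence
$\E e^{pf}\le e^4\Phi_{s_j}(X_j)^p$. Multiplying over the steps
proves~\eqref{eq:moment}.

Write $Y=X+G$. For (a), take $\vartheta=1/n$ and $p=2$, and use
$|\det Y|^2\le\Phi_\vartheta(Y)$ and $\Phi_{1+\vartheta}\le e\,\Phi_1$. For (b),
take $\vartheta=\gamma/(4n^2)$. By~\eqref{eq:inv} we have
$\vartheta\|Y^{-1}\|_F^2\le\frac12$ except with probability $\gamma/2$, and then
\eqref{eq:Phi} gives
\[
  \Phi_\vartheta(Y)\le|\det Y|^2\sum_j\big(\vartheta\|Y^{-1}\|_F^2\big)^j\le2|\det Y|^2 .
\]
By~\eqref{eq:moment} with $p=-1$ and Markov's inequality,
$\Phi_\vartheta(Y)\ge\frac\gamma2\vartheta^C\Phi_1(X)$ except with probability
$\gamma/2$.
\end{proof}

\begin{lemma}\label{lem:super}
For every $M\in\Cnn$ the function $z\mapsto\log\Phi_1(z\Id-M)-|z|^2$ is
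superharmonic.
\end{lemma}

\begin{proof}
The function is smooth, so we may assume that $X=z\Id-M$ is invertible. Let
$h(t,z)=\log\det(t\Id+X^*X)-t$, $W=(t\Id+X^*X)^{-1}$, and
$W'=(t\Id+XX^*)^{-1}$. Using $XWX^*=\Id-tW'$ and the Cauchy--Schwarz inequality,
we find
\begin{gather*}
  \partial_th=\tr W-1,\qquad-\partial_t^2h=\tr W^2,\qquad
  \partial_z\partial_{\bar z}h=t\tr(WW')\le t\tr W^2,\\
  |\partial_t\partial_zh|^2=|\tr(W^2X^*)|^2\le\tr W^2\,(\tr W-t\tr W^2).
\end{gather*}
Let $\langle\ \rangle$ denote the mean for the probability density proportional
to $e^h$ on $t>0$. This density is log-concave, and the Brascamp--Lieb
inequality~\cite[Theorem~4.1]{BL} bounds the variance of $\partial_zh$ by
$\langle|\partial_t\partial_zh|^2/(-\partial_t^2h)\rangle$. By~\eqref{eq:Phi},
\[
  \partial_z\partial_{\bar z}\log\Phi_1
  =\langle\partial_z\partial_{\bar z}h\rangle+\operatorname{Var}(\partial_zh)
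  \le\langle\tr W\rangle=1+\langle\partial_th\rangle\le1 ,
\]
the last step because $\int_0^\infty\partial_th\,e^h\,dt=-e^{h(0,z)}$.
\end{proof}

\begin{proposition}\label{prop:count}
Let $A\sim\mcN(\oA,\s^2\Id)$ with $\oA$ arbitrary, and fix $z_0\in\C$, $s>0$, and
$0<\gamma\le\frac12$. With probability at least $1-2\gamma$,
\[
  \sum_i\log_+\frac s{|\la_i-z_0|}\le\frac{s^2}{2\s^2}+C\log\frac n\gamma .
\]
\end{proposition}

\begin{proof}
By scaling we may take $\s=1$. Let $f(z)=\log|\det(z\Id-A)|^2$ and
$\varphi(z)=\log\Phi_1(z\Id-\oA)$, and let $\langle\ \rangle$ now be the mean over
the circle $|z-z_0|=s$. By Jensen's formula, twice the sum in the statement is
\[
  \langle f\rangle-f(z_0)=\langle f-\varphi\rangle
  +\big(\langle\varphi\rangle-\varphi(z_0)\big)+\big(\varphi(z_0)-f(z_0)\big).
\]
By convexity $\E e^{\langle f-\varphi\rangle}\le1$, so the first term is at most
$\log(1/\gamma)$ except with probability $\gamma$. The second is at most $s^2$ by
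Lemma~\ref{lem:super}. The third is bounded by Lemma~\ref{lem:det}(b).
\end{proof}

\section{Eigenvectors in a block Krylov space}\label{sec:krylov}

In this section and the next we work under the hypotheses of
Theorem~\ref{thm:block}. A quantity is \emph{moderate} if it is at most
$\Lambda^C$ for an absolute constant $C$ that does not depend on
$c_1,\ldots,c_4$. We write $\Mod$ for any such quantity. \emph{With high
probability} means with failure probability at most $\delta/20$. Fewer than twenty
such events will be used. An eigenpair is a \emph{target} if
$|\la|\ge(1-\eta/2)\varrho$.

Let $u_i$ be the left eigenvectors, scaled so that $u_i^*v_i=1$, and let
$\mathsf{gap}$ be the least distance between two eigenvalues.

\begin{lemma}\label{lem:moderate}
With high probability the following are moderate:
\[
  \|A\|_F,\quad\max_i\|A_{\la_i,v_i}^{-1}\|,\quad\max_i\|u_i\|,\quad
  1/\mathsf{gap},\quad1/\varrho,\quad\sup_{j\ge0}\|(A/\varrho)^j\|.
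\]
\end{lemma}

\begin{proof}
The first two follow from Markov's inequality and~\eqref{eq:cond}. For the third,
$\|u_i\|^2\le1+\|A\|_F^2\|A_{\la_i,v_i}^{-1}\|^2$ by~\cite[Lemma~3.3]{BC}. For
$j\ne i$ the number $\la_j-\la_i$ is an eigenvalue of $A_{\la_i,v_i}$, which bounds
the gap. Finally $\varrho\ge\mathsf{gap}/2$, and
$(A/\varrho)^j=\sum_i(\la_i/\varrho)^jv_iu_i^*$.
\end{proof}

We assume this event from now on. For the rest of the section we also assume
$k(d+1)<n$, so that steps 2 and 3 are executed. Then $n>d\ge2c_2L$, and so
$\|\s G\|\le4\s\sqrt n$ with high probability.

\subsection{The price of the unwanted eigenvalues}

For a target $\la$ define
\[
  \Gamma(\la):=\frac12\sum_{\la_i\ne\la,\ |\la_i|\ge(1-\eta)\varrho}
  \log\Big(1+\frac{9\eta^2\varrho^2}{|\la_i-\la|^2}\Big).
\]

\begin{lemma}\label{lem:Gamma}
With high probability, $\Gamma(\la)=\Oh(kL)$ for all targets $\la$, with an
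absolute implied constant.
\end{lemma}

\begin{proof}
Put $g=4\s\sqrt n$. Suppose first that $\varrho>16\s R$, so that
$\varrho>4g+16\nu$. Since $\varrho\le\|\oA\|+g$, we must have
$\nu=\|\oA\|_F/\sqrt k$. The singular values satisfy $s_i(A)\le s_i(\oA)+g$. The
function $t\mapsto(e^t-g)_+^2$ is increasing and convex, so Weyl's majorant
theorem~\cite[Theorem~II.3.6]{Bha} gives
\[
  \sum_i(|\la_i|-g)_+^2\le\sum_i(s_i(A)-g)_+^2\le\|\oA\|_F^2=k\nu^2 .
\]
Hence at most $k$ eigenvalues have modulus at least $\varrho/2$. Each contributes
$\Oh(L)$ to $\Gamma(\la)$, by Lemma~\ref{lem:moderate}.

Suppose now that $\varrho\le16\s R$. Then
$\eta\varrho\le\Delta:=16\s\sqrt{kL}$. By Lemma~\ref{lem:moderate} there is a
deterministic set of moderately many points $z_0$ such that every eigenvalue is
within $\min\{\mathsf{gap},\Delta\}$ of one of them. By
Proposition~\ref{prop:count} and a union bound, with high probability all these
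points satisfy
\begin{equation}\label{eq:net}
  \sum_i\log_+\frac{8\Delta}{|\la_i-z_0|}=\Oh(kL).
\end{equation}

Take such a $z_0$ next to $\la$. For $\la_i\ne\la$ we have
$|\la_i-z_0|\le2|\la_i-\la|$. If $|\la_i-\la|<\Delta$, the corresponding term of
$\Gamma(\la)$ is at most $\log(4\Delta/|\la_i-\la|)$. By~\eqref{eq:net} these terms
add up to $\Oh(kL)$.

Next, \eqref{eq:net} shows that every disc of radius $\Delta$ contains $\Oh(kL)$
eigenvalues: if it contains one, it lies within $3\Delta$ of some $z_0$. The
annulus $(1-\eta)\varrho\le|z|\le\varrho$ has width at most $\Delta$. Its part
within distance $2^{j+1}\Delta$ of $\la$ is therefore covered by $\Oh(2^j)$ such
discs. An eigenvalue at distance at least $2^j\Delta$ from $\la$ contributes
$\Oh(4^{-j})$. Summing over $j\ge0$ gives $\Oh(kL)$ again.
\end{proof}

\subsection{The matrix filter}

\begin{proposition}\label{prop:krylov}
With high probability, for every target $(\la,v)$ there are vectors
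$q_0,\ldots,q_d\in\C^k$ with $\|q_j\|\le\Mod\cdot\Lambda^{c_2}$ and
\[
  \Big\|\sum_{j=0}^d(A/\varrho)^jBq_j-v\Big\|\le\Mod\cdot\Lambda^{-c_2/2}.
\]
\end{proposition}

\begin{proof}
Fix $A$ and number the target $1$. Put $r=1-\eta$, $z_i=\la_i/\varrho$, and
$b_i=u_i^*B\in\C^{1\times k}$. For a polynomial $p(z)=\sum_{j\le d}p_jz^j$ with
coefficients in $\C^k$ we have
\begin{equation}\label{eq:filter}
  \sum_j(A/\varrho)^jBp_j=\sum_i\big(b_i\,p(z_i)\big)\,v_i .
\end{equation}
Let $I$ be the set of $i\ne1$ with $|z_i|\ge r(1+1/d)$. For $i\in I$ put
\[
  \phi_i(z):=\frac{r(z-z_i)}{r^2-\overline{z_i}z},\qquad\text{so that}\qquad
  |\phi_i(z)|^{-2}=1+\frac{(|z|^2-r^2)(|z_i|^2-r^2)}{r^2|z-z_i|^2}.
\]
On $|z|\ge r$, infinity included, $\phi_i$ is holomorphic and of modulus at most
one. Since $(1-r^2)/r\le3\eta$, we have
$\prod_{i\in I}|\phi_i(z_1)|\ge e^{-\Gamma(\la_1)}$.

We build a $k\times k$ matrix function $\Theta$, starting from $\Theta=\Id$. For
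each $i\in I$ in turn, choose an orthogonal projection $\Pi_i$ of rank one with
$b_i\Theta(z_i)(\Id-\Pi_i)=0$, and multiply $\Theta$ on the right by
$\Id-\Pi_i+\phi_i\Pi_i$. The final $\Theta$ is holomorphic, with
$\|\Theta\|\le1$, on $|z|\ge r$. It satisfies $b_i\Theta(z_i)=0$ for $i\in I$, and
$\det\Theta=\prod_{i\in I}\phi_i$. Consequently there is a unit vector $y$ with
\[
  \|\Theta(z_1)y\|\ge|\det\Theta(z_1)|^{1/k}\ge e^{-\Gamma(\la_1)/k}\ge1/\Mod,
\]
by Lemma~\ref{lem:Gamma}. This is where the width is used.

Expand $\Theta(z)=\sum_{j\ge0}\Theta_j(r/z)^j$. Cauchy's estimate gives
$\|\Theta_j\|\le1$. Let
\[
  p(z):=\sum_{j=0}^dr^jz^{d-j}\Theta_jy .
\]
Its coefficients have norm at most one. Summing geometric series gives
\begin{align*}
  \|p(z)-z^d\Theta(z)y\|&\le d\,r^d&&\text{if }|z|\ge r(1+1/d),\\
  \|p(z)\|&\le e(d+1)\,r^d&&\text{if }|z|\le r(1+1/d).
\end{align*}
Thus $|b_ip(z_i)|\le e(d+1)r^d\|b_i\|$ for every $i\ne1$. Here $d<n$, and
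$\|b_i\|$ is moderate with high probability.

For the target, $|z_1|\ge1-\eta/2\ge\sqrt r\ge r(1+1/d)$. Moreover
\[
  e^{-1}\Lambda^{-c_2}\le e^{-\eta d}\le r^{d/2}\le e^{-\eta d/2}\le\Lambda^{-c_2/2}.
\]
For $c_2$ large it follows that
$\|p(z_1)\|\ge r^{d/2}/\Mod-d\,r^d\ge r^{d/2}/\Mod$.

The vectors $u_i$ with $i\ne1$ are orthogonal to $v_1$, so $p$ depends on $B$ only
through $P_{v_1^\perp}B$. Also $u_1-v_1\perp v_1$. Given $P_{v_1^\perp}B$, the row
$b_1$ is therefore a translate of the standard Gaussian row $v_1^*B$. Hence
$|b_1p(z_1)|<t\|p(z_1)\|$ has probability at most $t^2$. With high probability,
then, $|b_1p(z_1)|\ge r^{d/2}/\Mod$ for all targets at once. Take
$q_j=p_j/(b_1p(z_1))$ and use~\eqref{eq:filter}.
\end{proof}

\subsection{Rounding errors}

\begin{lemma}\label{lem:K}
With high probability the computed matrix $K$ has moderate norm, its least
singular value is at least $\tau/\Mod$, and every target eigenvector is within
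distance $\e$ of its range.
\end{lemma}

\begin{proof}
The computed block $B_{j+1}$ is a positive multiple of $AB_j+E_j$, where
$\|E_j\|_F\le\Mod\cdot\ro\|B_j\|_F$. As $1/\varrho$ is moderate, we can write
$B_j=\gamma_jC_j$ with $\gamma_j>0$, where $C_0$ is the rounded $B$ and
\[
  \|C_{j+1}-(A/\varrho)C_j\|_F\le\Mod\cdot\ro\,\|C_j\|_F .
\]
All powers of $A/\varrho$ are moderate and $d<n$. Induction on $j$ therefore gives
$\|C_j-(A/\varrho)^jB\|_F\le\Mod\cdot\ro$. The $C_j$ are nonzero, because for a
dominant eigenvalue $\|u_i^*(A/\varrho)^jB\|=\|u_i^*B\|\ge1/\Mod$ with high
probability. The numbers $1/\gamma_j\le4\|C_j\|_F$ are moderate.

Let $q\in\C^m$ have the blocks $q_j/\gamma_j$, with $q_j$ from
Proposition~\ref{prop:krylov}. With high probability $\|Z\|$ is moderate, and then
\[
  \|Kq-v\|\le\Mod\cdot\big(\Lambda^{-c_2/2}+\Lambda^{c_2}(\ro+\tau)\big)\le\e .
\]
For the least singular value, apply~\eqref{eq:inv} to the first $m$ rows of
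$\tau^{-1}[B_0,\ldots,B_d]+Z$. Rounding this sum has no effect on the bound, since
$c_4$ is large in terms of $c_3$.
\end{proof}

\section{Proof of Theorems~\ref{thm:block} and~\ref{thm:main}}\label{sec:upper}

\subsection{Proof of Theorem~\ref{thm:block}}

By Lemma~\ref{lem:K}, or trivially if $K=\Id$, the residuals in step 6 are computed
with error $\Lambda^{\Oh(c_3)}\ro$, which is below $\sqrt\e/2$.

\smallskip\noindent{\em Part (a).}
A returned pair has $\|Ax-\zeta x\|\le2\sqrt\e$. Write $x=\sum_i\alpha_iv_i$.
Applying $u_i^*$ gives $|\alpha_i|\,|\la_i-\zeta|\le\Mod\cdot\sqrt\e$ for all $i$.
Some $|\alpha_i|$ is at least $1/n$, and for this index
$|\la_i-\zeta|\le\Mod\cdot\sqrt\e$. If $c_1$ is large, all other eigenvalues are at
distance at least $\mathsf{gap}/2$ from $\zeta$, so their coefficients are at most
$\Mod\cdot\sqrt\e$. Hence $\dpr(x,v_i)\le\Mod\cdot\sqrt\e$,
and~\eqref{eq:criterion} holds for $c_1$ large.

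\smallskip\noindent{\em Part (b).}
Fix a target $(\la,v)$. Write $K=QS$, where $Q$ has orthonormal columns and its
first column $w$ satisfies $\|w-v\|\le2\e$. The square matrix $S$ has the same
singular values as $K$. Put
\[
  \widehat H:=(\Omega Q)^{-1}\Omega AQ=SHS^{-1},\qquad J:=J(A,\la,w).
\]
By~\eqref{eq:J}, the matrix $J(A,\la,v)$ has a moderate inverse. So has $J$, which
differs from it by $\Mod\cdot\e$. The matrix $\Omega$ is independent of $Q$ and $J$,
and its product with any fixed orthonormal $m$-frame is standard Gaussian.
By~\eqref{eq:inv}, with high probability $\Omega$, $(\Omega Q)^{-1}$, and
$(\Omega JQ)^{-1}$ have moderate norms for all targets at once. The same is clear
if $K=\Omega=\Id$. In particular $\|\widehat H\|$ is moderate.

The matrix $(\Omega Q)^{-1}\Omega JQ$ has first column $e_1$, and its other columns
are those of $\widehat H-\la\Id$. It is block upper triangular and has a moderate
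inverse. Hence its lower right block $\widehat H_{\la,e_1}$ has a moderate inverse.
Moreover
\[
  \|\widehat He_1-\la e_1\|=\|(\Omega Q)^{-1}\Omega(A-\la\Id)w\|\le\Mod\cdot\e .
\]
Let $H'$ be $\widehat H$ with its first column replaced by $\la e_1$. Then
$(\la,e_1)$ is an eigenpair of $H'$ to which Lemma~\ref{lem:stewart} applies with a
moderate $T$.

The matrix $H$ is computed with error $\Lambda^{\Oh(c_3)}\ro$. Since $m\ge28$, with
high probability one of the calls to {\sf EIG} succeeds. Its output, after scaling
back, satisfies $\|H-VDV^{-1}\|\le\Lambda^{\Oh(c_3)}\ro$. For $c_4$ large,
$(SV)D(SV)^{-1}$ is then within $\Mod\cdot\e$ of $H'$. By Lemma~\ref{lem:stewart}
it has a simple eigenvalue $\zeta$ within $\Mod\cdot\e$ of $\la$, whose eigenvector
makes an angle at most $\Mod\cdot\e$ with $e_1$. Being simple, $\zeta$ is an entry of
$D$ whose column $y$ of $V$ gives this eigenvector as $Sy$. So $Ky=QSy$ is within
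angle $\Mod\cdot\e$ of $v$. The residual is at most $\Mod\cdot\e\le\sqrt\e/2$, and
the pair is returned. By part (a) it is associated with $(\la,v)$.

\smallskip\noindent{\em Cost.}
Steps 3 and 4 use at most $2d+1$ products of $A$ with $n\times k$ matrices. Step 6
obtains $Ax$ from $AK$. Outside {\sf EIG} there are $\Oh(L)$ further matrix
products. After padding, each is a product of an $n\times n$ matrix by an
$n\times m$ one, and splits into $d+1$ products of width $k$.

It remains to account for {\sf EIG}. Let $\mathsf R(a,b,c)$ be the tensor rank of
multiplying an $a\times b$ matrix by a $b\times c$ matrix. Since
$m\le\min\{n,k(d+1)\}$,
\[
  m^\omega\le\mathsf R(m,m,m)\le(d+1)\,\mathsf R(n,n,k).
\]
For $k=\lceil n^\kappa\rceil$ the right side is $(d+1)n^{\omega(\kappa)+o(1)}$.
Theorem~\ref{thm:eig} now gives the stated cost and precision. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

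Take $k=\lceil n^\kappa\rceil$. For (a) let $R=\sqrt n$. Then
$d=\Oh(n^{(1-\kappa)/2}L)$, and we choose $\kappa$ to attain $\beta$. For (b) let
$R=\sqrt n+1/(\s\sqrt k)$. Then
\[
  d=\Oh\Big(\Big(n^{(1-\kappa)/2}+\frac{n^{-\kappa}}\s\Big)L\Big).
\]
With $\kappa=1/\sqrt2$, inequality~\eqref{eq:uzn} gives
$\omega(\kappa)+\frac{1-\kappa}2<2.2072$ and $\omega(\kappa)-\kappa<1.3536$.

In both cases we output the returned pair with the largest $|\zeta|$. By
Theorem~\ref{thm:block} a dominant eigenvalue is represented in the list, and all
eigenvalues in the list have error at most $\Mod\cdot\sqrt\e$. It remains to see
that the largest modulus $\varrho$ exceeds the others by at least $1/\Mod$, with
high probability.

The moduli of the eigenvalues are the only issue here, and we separate them as
follows. Let $0<t<1$. By Lemma~\ref{lem:moderate}, outside an event of small
probability there is a fixed moderate $T\ge1$ bounding all the quantities listed
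there. Consider the matrices $A+z\Id$ with $z$ uniform in the disc of radius
$\s\delta/(100n)$. The law of $A+z\Id$ is within total variation $\delta/20$ of that
of $A$. Fix $A$ and two eigenvalues $\la_i\ne\la_j$. The function
$|\la_i+z|^2-|\la_j+z|^2$ is affine in $z$, with gradient of length at least $2/T$.
So the probability that $\big||\la_i+z|-|\la_j+z|\big|<t$ is at most
$\Mod\cdot t$. A union bound over pairs shows that all moduli differ by at least
$1/\Mod$, except with probability $\Oh(\delta)$. For $c_1$ large the selected pair
is thus associated with the dominant eigenvalue. Dividing $\delta$ by a constant
completes the proof. \qed

\subsection{Proof of Proposition~\ref{prop:errorless}}\label{sec:errorless}

We add a test of the output. Let $(\zeta,x)$ be a returned pair and
$J=J(A,\zeta,x)$. When Theorem~\ref{thm:block} succeeds, its proof shows that
$\|A\|_F$ and $\|J^{-1}\|_F$ are moderate and that $\|Ax-\zeta x\|\le2\sqrt\e$.

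Conversely, suppose these three bounds have been verified, with some fixed moderate
threshold. Then $(\zeta,x)$ is an exact eigenpair of $A'=A-(Ax-\zeta x)x^*$, and
$A'_{\zeta,x}=A_{\zeta,x}$. Lemma~\ref{lem:stewart} gives an eigenpair $(\la,v)$ of
$A$ within $\Mod\cdot\sqrt\e$ of $(\zeta,x)$. The matrix $J(A,\la,v)$ is close to $J$
and so has a moderate inverse. Hence~\eqref{eq:criterion} holds, if $c_1$ is large.

Only the bound on $J^{-1}$ is costly to verify. We compute an approximate inverse $X$
as in \S\ref{sec:fast}, and check that $\|X\|_F$ is below the threshold and that
$\|\Id-XJ\|_F\le\frac12$, with a margin for rounding. This takes $\Oh(L)$ products of
matrices $U,V$ with nonnegative integer entries of $\Oh(L)$ bits, after separating
signs and imaginary parts.

Each such product has unit cost $\Oh(n^2L)$, by the classical device of Kronecker
substitution. Let $t=2^{\Oh(L)}$ be a power of two exceeding all entries of $UV$, and
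compute $U\big(V(1,t,\ldots,t^{n-1})^T\big)$. The digits in base $t$ of its $i$th
coordinate form the $i$th row of $UV$. They can be read off with $\Oh(nL)$ comparisons
and arithmetic operations. So the test costs $\Oh(n^2L^2)$.

Now run the algorithm with $\delta_j=2^{-2^j}$ for $j=1,2,\ldots$, until a returned pair
passes the test. Stage $j+1$ is reached with probability at most $\delta_j$, while the
cost bound for stage $j$ is $2^{\Oh(j)}$ times that for the first stage. The expected
cost is therefore of the order of the first bound. \qed

\medskip
The long numbers occur only in this final test. Theorems~\ref{thm:block}
and~\ref{thm:main} make no use of them.

\section{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

The second assertion follows from the first, because the definition of $\beta$ gives
$n^{\omega(\kappa)}\ge n^{\beta-1/2}\sqrt{n^\kappa}$. We prove the first.

In this section $L:=\log n$. By conditioning on its random choices we may assume the
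algorithm deterministic. We let it ask, in one more round, for the product of $A$ with
its output. Then
\[
  \sum_j\sqrt{k_j}\le S:=\frac{2c\sqrt n}{L^3},\qquad\sum_jk_j\le S^2 .
\]
There are at most $S$ rounds. We pad shorter runs with empty rounds, in which nothing
changes.

\subsection{Planting an eigenvector}

For $\la\in\C$, let $\Prob_\la$ be the law of $(A,v)$, where $v$ is uniform on the unit
sphere and $A=\la vv^*+G(\Id-vv^*)$. We shall prove the following.

\begin{proposition}\label{prop:planted}
For every $p$ there is $c>0$ such that, for large $n$ and all $\la$ with
$0<|\la|^2\le n+L\sqrt n$, the output is within angle $\pi/4$ of $v$ with
$\Prob_\la$-probability at most $n^{-p}$.
\end{proposition}

This implies the theorem. The coarea formula on the variety of
eigentriples~\cite[Proposition~6.3]{BC} gives, for $A\sim\mcN(0,\Id)$ and a nonnegative
function $\chi$ of an eigentriple,
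\[
  \E\sum_i\chi(A,\la_i,v_i)
  =C_n\int_\C e^{-|\la|^2}\,\E_\la\big(\chi\,|\det A_{\la,v}|^2\big)\,d\la .
\]
For $\chi=1$ both sides equal $n$. Under $\Prob_\la$ the operator $A_{\la,v}$ is a
standard Gaussian matrix of order $n-1$ minus $\la\Id$. Let $\chi$ indicate that
$|\la|^2\le n+L\sqrt n$ and that the output is within $\pi/4$ of $v$. By the
Cauchy--Schwarz inequality and Lemma~\ref{lem:det}(a), the integral expression is at most
$n\cdot n^{(C-p)/2}$. For $p$ large this is below $1/(2n)$. By Kostlan's theorem, an
eigenvalue with $|\la|^2>n+L\sqrt n$ exists with probability less than $1/(2n)$.

From now on $\la$ is fixed and all probabilities refer to $\Prob_\la$.

\subsection{What the algorithm knows}

After $j$ rounds, let $X_j$ be the span of the vectors multiplied by $A$, and $Y_j$ the
span of those multiplied by $A^*$. The history $\mathcal T_j$ of the run determines
$\hA_j$ in the decomposition
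\[
  A=\hA_j+G_j,\qquad G_j:=P_{Y_j^\perp}AP_{X_j^\perp}.
\]
Put $N_j:=\dim Y_j^\perp$ and
\[
  w_j:=\frac{P_{X_j^\perp}v}{\|P_{X_j^\perp}v\|},\qquad
  f_j:=-G_jw_j=\frac{(\hA_j-\la\Id)v}{\|P_{X_j^\perp}v\|}\in Y_j^\perp .
\]
For a submersion $\psi$, we write $\boldsymbol\delta(\psi)$ for surface measure on
$\psi=0$ divided by the normal Jacobian of $\psi$.

\begin{lemma}\label{lem:posterior}
Almost surely $\hA_j-\la\Id$ is invertible and $P_{X_j^\perp}v\ne0$. Let
$W_j:=P_{X_j^\perp}(\hA_j-\la\Id)^{-1}|_{Y_j^\perp}$ and $Q_j:=W_j^*W_j$, so that
$w_j=W_jf_j$.
\begin{enumerate}
\item[(a)] Given $\mathcal T_j$ and $v$, the map $G_j\colon X_j^\perp\to Y_j^\perp$ is
standard Gaussian conditioned on $G_jw_j=-f_j$.
\item[(b)] Given $\mathcal T_j$, the law of $f_j$ is proportional to
$e^{-\|f\|^2}\boldsymbol\delta(f^*Q_jf-1)\,df$.
\end{enumerate}
\end{lemma}

\begin{proof}
We show by induction that $\hA_j-\la\Id$ is invertible and that, given $\mathcal T_j$, the
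pair $(G_j,[v])$ has law proportional to
\begin{equation}\label{eq:leray}
  e^{-\|G\|_F^2}\,\boldsymbol\delta\big((\hA_j+G-\la\Id)v\big)\,dG\,dv .
\end{equation}
This expression is invariant under scaling of $v$, and is read on the projective quotient.
For $j=0$ it is $\Prob_\la$.

If $\hA_j-\la\Id$ is invertible, every zero of the map in~\eqref{eq:leray} has
$P_{X_j^\perp}v\ne0$. The map is a submersion there: variations of $G$ span $Y_j^\perp$,
and variations of $v$ project onto $Y_j$. Its zero set is an affine bundle over a
nonempty Zariski open subset of the projective space of $\ker P_{Y_j}(\hA_j-\la\Id)$. It is
thus a connected complex manifold.

The next round splits $G=G'+G''$ orthogonally, in a way fixed by $\mathcal T_j$, and reveals
$G'$. So $\hA_{j+1}=\hA_j+G'$. The function $\det(\hA_j+G'-\la\Id)$ is holomorphic on our
manifold. It is not identically zero: for a unit vector $v\in\ker\hA_j$ orthogonal to
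$X_{j+1}+Y_{j+1}$, the point $(\la vv^*,[v])$ lies on the manifold and has $G'=0$. Hence
$\hA_{j+1}-\la\Id$ is almost surely invertible. Where it is, the map is a submersion in
$(G'',v)$ alone, and the coarea formula for the projection to $G'$ gives~\eqref{eq:leray} for
$j+1$.

Part (a) is immediate from~\eqref{eq:leray}. For (b), integrate out $G$. The vector $Gv$ is
Gaussian on $Y_j^\perp$ with variance $t=\|P_{X_j^\perp}v\|^2$ in each coordinate. After the
linear substitution $f=(\hA_j-\la\Id)v$ we obtain the measure $t^{-N_j}e^{-\|f\|^2/t}df$ on
$Y_j^\perp$, where $t=f^*Q_jf$. Fix the scale by $t=1$.
\end{proof}

We drop the index $j$ for a moment. The space $X+Y+AX+A^*Y$ has dimension at most $2S^2$. On
its orthogonal complement both $\hA$ and $\hA^*$ vanish. So $Q$ has the eigenvalue $|\la|^{-2}$
with multiplicity at least $n-2S^2\ge n/2$.

There is a unique real $\theta$ such that $\Id+\theta Q$ is positive definite and
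\[
  D:=Q(\Id+\theta Q)^{-1}\qquad\text{has}\qquad\tr D=1 ,
\]
since this trace decreases from $\infty$ to $0$ as $\theta$ runs through the admissible interval.
Put $g:=(\Id+\theta Q)^{1/2}f$. Lemma~\ref{lem:posterior}(b) says that, given $\mathcal T$, the
vector $g$ is standard Gaussian conditioned on $g^*Dg=1$. Since
$(\Id+\theta Q)^{-1}=\Id-\theta D$, we have
\begin{equation}\label{eq:fg}
  \|f\|^2=\|g\|^2-\theta .
\end{equation}
At least $n/2$ eigenvalues of $D$ equal $d_0:=1/(|\la|^2+\theta)$, and therefore $d_0\le2/n$.
Write the eigenvalues of $D$ as $d_i=d_0(1+\epsilon_i)$, $1\le i\le N$, and define
\[
  F:=\sum_i\epsilon_i^2 .
\]
This number measures how much the algorithm knows about the unseen part of $v$. We show that it
stays small. By part (b) of the next lemma, a large $F$ would make $\|f\|^2$ hard to predict, whereas
\S\ref{sec:rounds} shows that $\|f\|^2$ is easy to predict.

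\subsection{A Gaussian vector on a quadric}

\begin{lemma}\label{lem:quadric}
Let $g$, $D$, and $F$ be as above, and condition on $\mathcal T$.
\begin{enumerate}
\item[(a)] For every $p$ there is $C_p$ such that, for each Hermitian $M$, we have
$|g^*Mg-\tr M|\le C_pL\|M\|_F$ except with probability $n^{-p}$.
\item[(b)] If $F>0$, then $\|g\|^2$ lies in any given interval of length $\ell$ with probability
$\Oh(\ell/\sqrt{\min\{F,N\}})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma$ be an unconditioned standard Gaussian vector in $\C^N$, and put $Z=\gamma^*D\gamma$.
This is a linear combination of independent exponential variables. It is therefore log-concave, with
mean $1$ and variance $V=\sum_id_i^2\le1$. We use two facts on log-concave densities with mean zero and
identity covariance~\cite[Lemma~5.5 and Theorem~5.14]{LV}. In dimension one the value at zero is at
least $1/8$. In dimension two the density is bounded by an absolute constant. By the first fact, the
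density of $Z$ at $1$ is at least $1/(8\sqrt V)\ge1/8$.

(a) Let $\mathcal E$ be a subset of the quadric. On the event $\gamma/\sqrt Z\in\mathcal E$, the variable
$Z$ has density
\[
  \varphi_{\mathcal E}(z)=\pi^{-N}z^{N-1}\int_{\mathcal E}e^{-z\|x\|^2}\boldsymbol\delta(x^*Dx-1)\,dx .
\]
For $1-1/N\le z\le1$ this is at least $\varphi_{\mathcal E}(1)/e$. Consequently
\[
  \Prob\{g\in\mathcal E\}\le8\varphi_{\mathcal E}(1)
  \le8eN\,\Prob\{\gamma/\sqrt Z\in\mathcal E,\ 1-1/N\le Z\le1\}.
\]
Let $\mathcal E$ be the set where the asserted bound fails. Since $|\tr M|/N\le\|M\|_F$, the event on the
right implies $|\gamma^*M\gamma-\tr M|\ge(C_pL/2-1)\|M\|_F$. Bernstein's inequality makes its probability
at most $n^{-p}/(8eN)$ when $C_p$ is large.

(b) The pair $(\|\gamma\|^2,Z)$ is log-concave, and its covariance matrix has determinant $NV-1$. By the two
facts above, the density of $\|\gamma\|^2$ conditioned on $Z=1$ is $\Oh(\sqrt{V/(NV-1)})$. At most $N/2$ of the
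$\epsilon_i$ are nonzero, so
\[
  \frac{NV-1}V=\frac{NF-(\sum_i\epsilon_i)^2}{\sum_i(1+\epsilon_i)^2}
  \ge\frac{NF/2}{2N+2F}\ge\frac{\min\{F,N\}}8 .\qedhere
\]
\end{proof}

\subsection{The effect of one round}\label{sec:rounds}

Let $s_j:=N_j-\|f_j\|^2$. We consider the round that leads from stage $j$ to stage $j+1$, write $k\ge1$ for its
width, and omit the index $j$ where possible. Let $b$ be the Euclidean norm of the vector of the $k$ largest
eigenvalues of $D$. Then
\begin{equation}\label{eq:b}
  b\le d_0(\sqrt k+\sqrt F),\qquad\text{and}\qquad\theta b\le\sqrt k\quad\text{if }\theta\ge0 .
\end{equation}

\smallskip\noindent{\em A product with $A^*$.}
Let $\Pi$ be the projection onto $Y_{j+1}\cap Y_j^\perp$ and put $a_j:=\tr(\Pi D)$. We have
$f_{j+1}=(\Id-\Pi)f$, so
\begin{equation}\label{eq:left}
  s_{j+1}=s_j-\tr\Pi+\|\Pi f\|^2 .
\end{equation}
Here $\|\Pi f\|^2=g^*Mg$ with $M=(\Id-\theta D)^{1/2}\Pi(\Id-\theta D)^{1/2}$. This matrix has
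$\tr M=\tr\Pi-\theta a_j$ and $\|M\|_F\le\sqrt k+|\theta|b$. For such a round we set $\xi_j:=0$ and $\mu_j:=0$.

\smallskip\noindent{\em A product with $A$.}
Let $\xi_j:=\|P_{X_{j+1}}w_j\|^2$. Write $W=UQ^{1/2}$ with $U$ a partial isometry. Put
$\Pi:=U^*P_{X_{j+1}\cap X_j^\perp}U$ and $a_j:=\tr(\Pi D)$. Then $\xi_j=g^*Mg$ with $M=D^{1/2}\Pi D^{1/2}$.
This matrix has rank at most $k$ and satisfies $0\preceq M\preceq D$. Hence $\tr M=a_j$ and $\|M\|_F\le b$.

We have $w_{j+1}=\sqrt{1-\xi_j}\,w_j+\sqrt{\xi_j}\,w'$ for a unit vector $w'\in X_j^\perp$ orthogonal to $w_j$. By
Lemma~\ref{lem:posterior}(a),
\[
  f_{j+1}=\sqrt{1-\xi_j}\,f_j+\sqrt{\xi_j}\,g_j',
\]
where $g_j'=-G_jw'$ is standard Gaussian in $Y_j^\perp$ given $\mathcal T_j$ and $v$. Thus
\begin{equation}\label{eq:right}
  s_{j+1}=(1-\xi_j)s_j+\xi_j(N_j-\|g_j'\|^2)-\mu_j,\qquad
  \mu_j:=2\sqrt{\xi_j(1-\xi_j)}\operatorname{Re}\langle f_j,g_j'\rangle .
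\end{equation}
The $\mu_j$ are martingale differences for the filtration generated by $v$ and the $\mathcal T_j$. Conditionally
they are Gaussian, with variance at most $2\xi_j\|f_j\|^2\le2\xi_j\|A\|^2$.

\smallskip
In both cases $a_j$ is determined by $\mathcal T_j$, and $0\le a_j\le\min\{1,\sqrt k\,b\}$. Define
\[
  m_0:=n-|\la|^2,\qquad m_{j+1}:=(1-a_j)m_j .
\]
Then $m_j$ is determined by $\mathcal T_j$, and $m_j\ge-L\sqrt n$. It will be our prediction of $s_j$.

\subsection{Proof of Proposition~\ref{prop:planted}}

Put $p'=p+3$. Implied constants below may depend on $p$, but not on $c\le1$. Let $K:=C_{p'}+1$. Call stage $j$
\emph{regular} if
\[
  F_j\le\frac n{L^2}\qquad\text{and}\qquad|\theta_j-m_j|\le KL\sqrt n .
\]
This is a property of $\mathcal T_j$. Stage $0$ is regular, since $F_0=0$ and $\theta_0=s_0=m_0$. At a regular stage
$\theta\ge-(K+1)L\sqrt n$. As $k\le S^2\le n/L^2$ for large $n$, \eqref{eq:b} gives
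\begin{equation}\label{eq:regular}
  b\le\frac4{L\sqrt n},\qquad a_j\le\frac{4\sqrt k}{L\sqrt n},\qquad|\theta|b=\Oh(\sqrt k).
\end{equation}

Let $\mathcal G$ be the event that $\|A\|\le6\sqrt n$ and that, at every stage, the following hold:
\begin{itemize}
\item the bound of Lemma~\ref{lem:quadric}(a), with exponent $p'$, both for the matrix $M$ of that round and for
$M=\Id$;
\item $\big|\|g_j'\|^2-N_j\big|\le L\sqrt n$, if the round is a product with $A$.
\end{itemize}
By~\eqref{eq:fg}, on $\mathcal G$ we have
\begin{equation}\label{eq:stheta}
  |s_j-\theta_j|\le C_{p'}L\sqrt n\qquad\text{for all }j .
\end{equation}

Suppose that $\mathcal G$ holds and stage $j$ is regular. For a product with $A$ we get
$|\xi_j-a_j|=\Oh(Lb)$, and so by~\eqref{eq:regular}
\begin{equation}\label{eq:xi}
  \xi_j=\Oh(\sqrt{k/n}).
\end{equation}
Together with~\eqref{eq:stheta} this gives
\[
  \xi_js_j=\xi_j\theta_j+\Oh(L\sqrt k)=a_j\theta_j+\Oh(L\sqrt k),\qquad
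  \xi_j(N_j-\|g_j'\|^2)=\Oh(L\sqrt k).
\]
By~\eqref{eq:right}, and by~\eqref{eq:left} for a product with $A^*$, both kinds of round satisfy
\[
  s_{j+1}=s_j-a_j\theta_j-\mu_j+\Oh(L\sqrt k).
\]
Also $a_j|\theta_j-m_j|=\Oh(\sqrt k)$ by~\eqref{eq:regular}. Therefore
\begin{equation}\label{eq:step}
  s_{j+1}-m_{j+1}=s_j-m_j-\mu_j+\Oh(L\sqrt k).
\end{equation}

If $\mathcal G$ holds and all stages before $j$ are regular, then by~\eqref{eq:xi} the conditional variances of
$\mu_0,\ldots,\mu_{j-1}$ add up to at most some fixed $V_0=\Oh(S\sqrt n)$. The exponential martingale inequality says that
\[
  \Prob\Big\{\text{for some $j$, }\Big|\sum_{i<j}\mu_i\Big|\ge t
  \text{ while the variances add up to at most }V_0\Big\}\le2e^{-t^2/(2V_0)} .
\]
Take $t=\sqrt{2p'LV_0}$, and remove this event from $\mathcal G$. The resulting event, still called $\mathcal G$, fails with
probability at most $n^{1-p'}$ for large $n$.

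Summing~\eqref{eq:step}, we conclude that on $\mathcal G$, if all stages before $j$ are regular, then
\begin{equation}\label{eq:predict}
  |s_j-m_j|\le\Delta,\qquad\text{where}\quad
  \Delta=\Oh\Big(LS+\sqrt{LS\sqrt n}\Big)=\Oh\Big(\frac{\sqrt{cn}}L\Big).
\end{equation}
For large $n$, \eqref{eq:stheta} and~\eqref{eq:predict} give $|\theta_j-m_j|\le KL\sqrt n$. So on $\mathcal G$ the first
irregular stage, if there is one, has $F_j>n/L^2$.

Let $\mathcal A_j$ be the event that all stages before $j$ are regular and $F_j>n/L^2$. It is determined by $\mathcal T_j$. Since
$s_j=N_j+\theta_j-\|g\|^2$, Lemma~\ref{lem:quadric}(b) shows that on $\mathcal A_j$
\[
  \Prob\{|s_j-m_j|\le\Delta\mid\mathcal T_j\}=\Oh(\Delta L/\sqrt n)=\Oh(\sqrt c).
\]
We now fix $c$ so that this is at most $\frac12$. By~\eqref{eq:predict}, the inequality $|s_j-m_j|>\Delta$ can occur on
$\mathcal A_j$ only if $\mathcal G$ fails. Hence $\Prob(\mathcal A_j)\le2n^{1-p'}$.

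It follows that, except with probability $(2S+1)n^{1-p'}\le n^{-p}$, the event $\mathcal G$ holds and every stage is regular. In
that case~\eqref{eq:xi} shows that the final space $X$ satisfies
\[
  \|P_{X^\perp}v\|^2=\prod_j(1-\xi_j)\ge1-\Oh(S/\sqrt n)>\tfrac12 .
\]
The output lies in $X$, so its angle with $v$ exceeds $\pi/4$. \qed

{\small
\begin{thebibliography}{99}

\bibitem{ABZ} A.~Amanov, M.~van den Berg, and J.~Zuiddam.
Multiplying matrices via polynomials: exposition and barriers. arXiv:2610.30054, 2026.

\bibitem{Arm} D.~Armentano. Complexity of path-following methods for the eigenvalue problem.
{\em Found. Comput. Math.}, 14, 2014.

\bibitem{ABBCS} D.~Armentano, C.~Beltr\'an, P.~B\"urgisser, F.~Cucker, and M.~Shub.
A stable, polynomial-time algorithm for the eigenpair problem.
{\em J. Eur. Math. Soc.}, 20, 2018. arXiv:1505.03290.

\bibitem{BGKS} J.~Banks, J.~Garza-Vargas, A.~Kulkarni, and N.~Srivastava.
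Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time.
{\em Found. Comput. Math.}, 23, 2023. arXiv:1912.08805.

\bibitem{Bha} R.~Bhatia. {\em Matrix Analysis}. Springer, 1997.

\bibitem{BL} H.~J. Brascamp and E.~H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler
theorems, including inequalities for log concave functions, and with an application to the diffusion equation.
{\em J. Funct. Anal.}, 22, 1976.

\bibitem{BC} P.~B\"urgisser and F.~Cucker. A stable, polynomial-time algorithm for the eigenpair problem.
arXiv:1410.0116, 2014.

\bibitem{CEMMU} C.~Chen, E.~N.~W. Epperly, M.~W. Mahoney, R.~A. Meyer, and J.~Urschel.
A new angle on matrix-vector complexity. arXiv:2611.31955, 2026.

\bibitem{CZ} K.~Chen and Z.~Zhang. The empirical spectral distribution of i.i.d.\ random matrices with random
perturbations. arXiv:2410.21919, 2024.

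\bibitem{Col1} M.~J. Colbrook. Deterministic regularisation of the nonsymmetric eigenproblem.
arXiv:2611.28614, 2026.

\bibitem{Col2} M.~J. Colbrook. Schur decomposition with logarithmic precision in cubic time up to logarithmic
factors. arXiv:2611.29923, 2026.

\bibitem{EJ} L.~Erd\H{o}s and H.~C. Ji. Wegner estimate and upper bound on the eigenvalue condition number of
non-Hermitian random matrices. arXiv:2301.04981, 2023.

\bibitem{KW} P.~Kacham and D.~P. Woodruff. Faster algorithms for Schatten-$p$ low rank approximation.
In {\em APPROX/RANDOM}, 2024.

\bibitem{Kos} E.~Kostlan. On the spectra of Gaussian matrices. {\em Linear Algebra Appl.}, 162--164, 1992.

\bibitem{LV} L.~Lov\'asz and S.~Vempala. The geometry of logconcave functions and sampling algorithms.
{\em Random Structures Algorithms}, 30, 2007.

\bibitem{OAI2} OpenAI. Complex matrix multiplication below 2.258 and rectangular bounds. Preprint, September 2026.

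\bibitem{OAI1} OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, October 2026.

\bibitem{OAI3} OpenAI. The matrix multiplication exponent is nine fourths. Preprint, November 2026.

\bibitem{PV} R.~Peng and S.~Vempala. Solving sparse linear systems faster than matrix multiplication.
In {\em SODA}, 2021.

\bibitem{Pot} V.~P. Potapov. The multiplicative structure of $J$-contractive matrix functions.
{\em Trudy Moskov. Mat. Obshch.}, 4, 1955.

\bibitem{Shao} N.~Shao. Stabilizing the Rayleigh--Ritz procedure by randomization. arXiv:2604.01037, 2026.

\bibitem{SER} M.~Simchowitz, A.~El Alaoui, and B.~Recht. Tight query complexity lower bounds for PCA via finite
sample deformed Wigner law. In {\em STOC}, 2018.

\bibitem{SS} G.~W. Stewart and J.-G. Sun. {\em Matrix Perturbation Theory}. Academic Press, 1990.

\bibitem{Uzn} P.~Uzna\'nski. Rectangular matrix multiplication from polynomial products. arXiv:2610.10494, 2026.

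\end{thebibliography}
}

\end{document}
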